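\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbf P}
\renewcommand{\L}{\mathcal L}
\renewcommand{\H}{\mathcal H}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\fA}{\mathfrak A}
\newcommand{\ld}{\lambda}
\newcommand{\Ld}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ran}{Ran}

\begin{document}

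\title[Gibbs dynamics with harmonic potential]{Invariant Gibbs dynamics for the planar cubic Schr\"odinger equation with harmonic potential, without radial symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Wick ordered defocusing cubic Schr\"odinger equation with harmonic potential on $\R^2$, with no symmetry assumption. Its frequency-truncated Gibbs measures are shown to converge to a non-Gaussian measure. The limit is singular with respect to the base Gaussian measure and lives on distributions one full derivative below the critical space $L^2$. We prove that the equation is almost surely globally well-posed for this measure, and that the measure is invariant. For the harmonic potential, such a theorem was known in dimension one and for radial data.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the measure on $\mathcal S'(\R^2)$ with the formal expression
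\begin{equation}\label{formal}
d\rho=\mathcal Z^{-1}e^{-H(u)}du,\qquad
H(u)=\int_{\R^2}\Big(|\nabla u|^2+|x|^2|u|^2+\frac\ld2|u|^4\Big)dx,
\end{equation}
and its relation to the nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
i\partial_tu=(-\Delta+|x|^2)u+\ld|u|^2u,\qquad (t,x)\in\R\times\R^2 .
\end{equation}
In our convention $\ld>0$ is the defocusing case. Equation \eqref{nls} is the Gross--Pitaevskii equation of a trapped planar Bose gas, and its spectral truncations are used to model such a gas at positive temperature \cite{Blakie}. Since $H$ is conserved, $\rho$ should be invariant. To prove this, one has to construct $\rho$ and then solve \eqref{nls}, uniquely and for all times, for $\rho$-almost every initial datum.

We first recall the periodic theory. It began with Lebowitz, Rose and Speer \cite{LRS} and Bourgain \cite{BO94} on the circle. On $\mathbb T^2$ the field is a distribution and the nonlinearity has to be Wick ordered. Bourgain \cite{BO96} constructed the invariant dynamics for the defocusing cubic equation, and Deng, Nahmod and Yue \cite{DNY} treated all odd powers. For the focusing cubic equation on $\mathbb T^2$, Brydges and Slade \cite{BS} showed that the natural construction of the measure fails; see also \cite{GOTT}.

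With a harmonic potential, Burq, Thomann and Tzvetkov \cite{BTT} proved global well-posedness and invariance on $\R$, and Deng \cite{Deng} did so for radial functions on $\R^2$. The focusing measures were classified in \cite{RSTW}, and other traps were considered in \cite{DR,DRTW}. Our starting point is the recent work of Greco and Wang \cite{GW} on the mass-critical power, which is the cubic one in the plane, with a focusing coupling that tends to zero as the truncation is removed. They found a Gaussian limit (possibly with a mass cut-off) at weak coupling, and no limit in total variation at strong coupling. This leaves the defocusing sign as the place to look for an interacting equilibrium at the critical power.

In dimension $d\ge2$, all these results on traps assume radial symmetry. The assumption changes the problem: a radial field has the degrees of freedom of a one-dimensional one, and its nonlinearity needs no renormalization. Without symmetry, Poiret, Robert and Thomann \cite{PRT} solved the equation for random data in $L^2$. De Bouard, Debussche and Fukuizumi \cite{BDF} introduced the inhomogeneous Wick ordering used below, and constructed solutions and an invariant measure for the equation with dissipation and space-time white noise, where parabolic smoothing is available. To our knowledge, the Hamiltonian problem has remained open, even locally in time. It has three features which the radial problem lacks.
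\begin{itemize}
\item The data have regularity just below $-1$ in the Sobolev scale of the oscillator. Even the first Picard iterate is only estimated just below $L^2$.
\item The linearization around the free wave has no smoothing to offer, and pointwise bounds for the free wave lose logarithms.
\item The Gibbs measure is singular with respect to the Gaussian measure.
\end{itemize}
Our main result, Theorem \ref{T2}, solves this problem. It is the counterpart for \eqref{nls} of Bourgain's theorem \cite{BO96}.

\subsection{The harmonic oscillator}
Let $\L=-\Delta+|x|^2$ and $S(t)=e^{-it\L}$. The products of Hermite functions $h_k(x)=h_{k_1}(x_1)h_{k_2}(x_2)$, $k\in\mathbb N_0^2$, form a real orthonormal basis of $L^2(\R^2)$, with
\[
\L h_k=\nu_k^2h_k,\qquad \nu_k^2=2(k_1+k_2+1).
\]
In particular $S(t)$ has period $\pi$. We set $\|f\|_{\H^s}=\|\L^{s/2}f\|_{L^2}$. The letters $n,J,L,M,N$ denote dyadic numbers in $\{2,4,8,\dots\}$, and
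\[
\P_N=\ind_{\{\L\le N^2\}},\qquad \Pi_N=\P_N-\P_{N/2},\qquad \P_1=0.
\]
The Duhamel operator is $\I_aG(t)=-i\int_a^tS(t-t')G(t')\,dt'$, and $\I=\I_0$.

Fix the conjugate exponents $p=\frac{21}{11}<2$ and $q=\frac{21}{10}$. For a compact interval $I$ and $v\in C(I;L^2)$, let
\[
\|v\|_{V(I)}=\sup_{t\in I}\|v(t)\|_{L^2}+\sup_{t_0<\dots<t_m\text{ in }I}\Big(\sum_j\big\|S(-t_{j+1})v(t_{j+1})-S(-t_j)v(t_j)\big\|_{L^2}^p\Big)^{1/p}.
\]
Let $\mathcal Y(I)$ be the space of $y\in C(I;L^2)$ such that $\sup_NN^\alpha\|\Pi_Ny\|_{V(I)}<\infty$ for some $\alpha>0$.

\subsection{Measure construction and main results}
Let $\mu$ be the law of $\sum_k\nu_k^{-1}g_kh_k$, where the $g_k$ are independent standard complex Gaussians with $\E|g_k|^2=1$. It is carried by $\H^{-1-\eps}$ for every $\eps>0$, and $\mu(\H^{-1})=0$. Let $\F_n$ be the $\sigma$-algebra generated by $\P_nu$, and define
\begin{gather*}
\sigma_n(x)=\E_\mu|\P_nu(x)|^2,\qquad F_n(u)=\big(|\P_nu|^2-2\sigma_n\big)\P_nu,\\
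R_n(u)=\frac12\int_{\R^2}\big(|\P_nu|^4-4\sigma_n|\P_nu|^2+2\sigma_n^2\big)dx,\qquad
d\rho_n=\mathcal Z_n^{-1}e^{-\ld R_n}d\mu\quad(\ld>0).
\end{gather*}

\begin{theorem}\label{T1}
Let $\ld>0$. The measures $\rho_n$ converge weakly on $\H^{-1-\eps}$, for every $\eps>0$, to a probability measure $\rho$, and
\begin{equation}\label{TV}
\sup_{E\in\F_n}|\rho(E)-\rho_n(E)|\les n^{-1/2}.
\end{equation}
The measure $\rho$ is not Gaussian, and $\rho$ and $\mu$ are mutually singular.
\end{theorem}

The truncated equation is
\begin{equation}\label{nlsn}
i\partial_tu^n=\L u^n+\ld\P_nF_n(u^n),\qquad u^n(0)=\P_nu_0 .
\end{equation}
It is a Hamiltonian system on $\Ran\P_n$ which conserves the $L^2$ norm, so its solutions $u^n(t)=\Phi_n(t)u_0$ are global. By Liouville's theorem it preserves the law of $\P_nu_0$ under $\rho_n$. We say that $u$ \emph{solves the Wick ordered equation} on a compact interval $I\ni0$ if
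\begin{equation}\label{wnls}
u=S(t)u_0+\ld\lim_{n\to\infty}\I\,\P_nF_n(u),
\end{equation}
where the limit is required to exist in $C(I;\H^{-1})$.

\begin{theorem}\label{T2}
Let $\ld>0$. For $\rho$-almost every $u_0$, the following hold on every compact interval $I\ni0$.

\smallskip\noindent
\textup{(i) (convergence).} The solutions $u^n$ of \eqref{nlsn} converge in $C(I;\H^{-1-\eps})$, for every $\eps>0$. The limit $u(t)=\Phi(t)u_0$ solves \eqref{wnls}.

\smallskip\noindent
\textup{(ii) (structure and uniqueness).} The limit $\zeta=\lim_n\I\,\P_nF_n(S(t)u_0)$ exists in $C(I;L^4)$. The function $u$ belongs to the class
\[
S(t)u_0+\ld\zeta+\mathcal Y(I),
\]
and it is the only solution of \eqref{wnls} in this class.

\smallskip\noindent
Moreover, we have:

\smallskip\noindent
\textup{(iii) (invariance).} Each map $\Phi(t)$ preserves $\rho$. For all $t,t'\in\R$, $\Phi(t+t')=\Phi(t)\Phi(t')$ holds $\rho$-almost surely.
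\end{theorem}

The local theory does not depend on the sign of the coupling.

\begin{theorem}\label{T3}
Let $\ld\in\R$. For $\mu$-almost every $u_0$ there is $T>0$ such that \textup{(i)} and \textup{(ii)} of Theorem \ref{T2} hold on $[-T,T]$.
\end{theorem}

We briefly describe the proof. A function of frequency $L$ lives in $\{|x|\les L\}$, and a wave of frequency $N\gg L$ crosses this ball in time $L/N$. Together with the oscillation of the free wave, this controls all interactions between well separated frequencies. For comparable frequencies, we use Gaussian concentration and Strichartz estimates on small space-time boxes to show that no linear solution can concentrate on the peaks of the free wave. What remains is a loss of less than one logarithm, which is absorbed by letting the regularity decrease slowly in time. To handle the singularity of $\rho$, we prove that on $\F_M$ it has a density of size $\exp(C\log^9M)$, up to a very small error. Hence estimates that involve only frequencies below $M$, and that hold with high enough $\mu$-probability, pass to $\rho$.

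Several ingredients come from earlier work. The globalization follows Bourgain \cite{BO94,BO96}, and expansions beyond the free wave were used in \cite{BOP}, among others. Estimates with decreasing regularity go back to Bahouri and Chemin \cite{BC}, and Strichartz estimates on frequency-dependent short intervals were exploited in \cite{BGT}. The variational bound and the use of Wick powers as martingales in the scale follow Barashkov and Gubinelli \cite{BG,BG2}. Invariance of singular Gibbs measures was proved for wave equations, by other methods, in \cite{Br,OOT,BDNY}.

\section{Notations and preliminary lemmas}

Fix $T_0\ge\pi$ and let $I_0=[0,T_0]$. Unless stated otherwise, time intervals lie in $I_0$, space-time norms are taken over $I_0\times\R^2$, and $\E=\E_\mu$. Constants may depend on $T_0$ and $\ld$. We write $\ell_N=\log_2N\ge1$. In an estimate involving several dyadic frequencies, $\Ld$ denotes the largest of them, and $X\lea Y$ means that $X\le C_\eps\Ld^\eps Y$ for every $\eps>0$.

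\subsection{Deterministic estimates}
Let $K_N(t;x,y)$ and $C_N(t;x,y)$ be the kernels of $S(t)\Pi_N$ and $S(t)\Pi_N\L^{-1}$. Both are symmetric in $x,y$.

\begin{lemma}\label{Lker}
For multi-indices $a,b$, for $2\le r\le\infty$, and for $f_i\in\Ran\P_J$ and $m\in\mathbb N$,
\begin{gather}
\|x^a\partial^b\P_Nf\|_{L^r}\les N^{|a|+|b|+1-\frac2r}\|f\|_{L^2},\label{bern}\\
\|\Pi_M(f_1f_2f_3)\|_{L^2}\les_m(J/M)^{2m}J^2\textstyle\prod_i\|f_i\|_{L^2}.\label{prod}
\end{gather}
Moreover, uniformly in $t,x,y$,
\begin{gather}
\|K_N(t;x,\cdot)\|_{L^2}\les N,\qquad \|C_N(t;x,\cdot)\|_{L^2}\les N^{-1},\label{row}\\
\|C_N(t)\|_{L^2(\R^4)}\les1,\qquad |C_N(t;x,y)|\les e^{-(|x|^2+|y|^2)/(4N^2)},\label{HS}\\
|K_N(t;x,y)|+N^2|C_N(t;x,y)|\les\ell_N\big(N^{-2}+|\sin2t|\big)^{-1}.\label{disp}
\end{gather}
\end{lemma}

\begin{proof}
For $\re\tau>0$, Mehler's formula \cite{Th} reads
\begin{equation}\label{mehler}
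e^{-\tau\L}(x,y)=\frac1{2\pi\sinh2\tau}\exp\Big(-\frac{\tanh\tau}4|x+y|^2-\frac{\coth\tau}4|x-y|^2\Big).
\end{equation}
With $\tau=N^{-2}$ and $y=x$ it gives $\sum_{\nu_k\le N}h_k(x)^2\les N^2e^{-|x|^2/(2N^2)}$. This implies \eqref{row}, \eqref{HS}, and \eqref{bern} for $a=b=0$. The general case of \eqref{bern} follows by writing $x_j,\partial_j$ in terms of creation and annihilation operators. For \eqref{prod}, apply $\L^m$ to the product and use the Leibniz rule and \eqref{bern}.

With $\tau=N^{-2}+it$, \eqref{mehler} gives $|e^{-\tau\L}(x,y)|\les(N^{-2}+|\sin2t|)^{-1}$. The operators with kernels $K_N(t)$ and $N^2C_N(t)$ have the form $\psi(\L)e^{-\tau\L}$, where the sequence $\psi(2j)$ has $O(N^2)$ nonzero terms and total variation $O(1)$. Thus
\[
\psi(\L)=\frac1\pi\int_0^\pi\check\psi(t')S(t')\,dt',\qquad
|\check\psi(t')|=\Big|\sum_j\psi(2j)e^{2ijt'}\Big|\les(N^{-2}+|\sin t'|)^{-1}.
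\]
Convolving the two bounds and using $|\sin2t|\le|\sin2(t+t')|+2|\sin t'|$ yields \eqref{disp}.
\end{proof}

Two consequences will be used repeatedly. By \eqref{row}, Cauchy--Schwarz and Schur's test, the pointwise products of kernels satisfy
\begin{equation}\label{schur}
\big\||K_NC_L|(t)\big\|_{L^2\to L^2}\les N/L,\qquad \big\||C_LC_{L'}|(t)\big\|_{L^2\to L^2}\les(LL')^{-1}.
\end{equation}
By \eqref{disp},
\begin{equation}\label{decor}
\int_{-T_0}^{T_0}\|C_L(t)\|_{L^\infty(\R^4)}\,dt\les L^{-2}\ell_L^2 .
\end{equation}

Next we record the Strichartz and local smoothing estimates.

\begin{lemma}\label{Lstr}
On bounded time intervals,
\begin{equation}\label{str}
\|S(t)\phi\|_{L^4_{t,x}}\les\|\phi\|_{L^2},\qquad
\big\|\jb{x/L}^{-1}S(t)\Pi_N\phi\big\|_{L^2_{t,x}}\les(L/N)^{1/2}\|\phi\|_{L^2}.
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from \eqref{mehler} and \cite{KT}. For the second we may assume $L\le N$ and $N\ge8$. By symmetry we may also assume that $\phi=\sum c_kh_k\in\Ran\Pi_N$ involves only $k_1\ge k_2$, so that $k_1\sim N^2$. By orthogonality in $x_2$ and in $t$,
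\[
\int_0^\pi\!\!\int_{\R^2}\jb{x_1/L}^{-2}|S(t)\phi|^2dx\,dt=\pi\sum_k|c_k|^2\int_\R\jb{x_1/L}^{-2}h_{k_1}(x_1)^2dx_1 .
\]
The classical bound $h_m(x_1)^2\les m^{-1/2}$ for $|x_1|\le\sqrt m$, see \cite[\S1.5]{Th}, shows that the last integral is $O(L/N+L^2/N^2)$.
\end{proof}

An \emph{$N$-atom} on $I$ is a function $w=\sum_j\ind_{I_j}(t)S(t)\phi_j$, where $\{I_j\}$ is a finite partition of $I$ into intervals, $\phi_j\in\Ran\Pi_N$, and $\sum_j\|\phi_j\|_{L^2}^q\le1$. The duality of $\ell^p$ and $\ell^q$ gives, for $I=[a,b]$,
\begin{equation}\label{dual}
\|\Pi_N\I_aG\|_{V(I)}\le2\sup_{N\text{-atoms }w}\Big|\int_I\int_{\R^2}G\,\overline w\,dx\,dt\Big|.
\end{equation}
We use the following \emph{transference principle}. Suppose that linear operators $\mathsf B(t)$ from $\Ran\Pi_N$ to a Banach space $\mathsf E$ satisfy $\|\mathsf B(t)S(t)\phi\|_{L^r(I;\mathsf E)}\le\kappa\|\phi\|_{L^2}$. If $r\ge q$, then clearly $\|\mathsf Bw\|_{L^r(I;\mathsf E)}\le\kappa$ for every $N$-atom $w$. If $r>p$, then $\|\mathsf Bv\|_{L^r(I;\mathsf E)}\les\kappa\|v\|_{V(I)}$ for every $v=\Pi_Nv$. The second statement is the embedding of right-continuous functions of finite $p$-variation into the atomic space $U^r$; see \cite[Corollary 2.6]{HHK}.

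Define
\[
\|f\|_{E_N}=\sum_{|a|+|b|\le2}N^{-|a|-|b|}\|x^a\partial^bf\|_{L^4(\R^2)}.
\]
The operators $S(-t)x_jS(t)$ and $S(-t)\partial_jS(t)$ are combinations of $x_j,\partial_j$ with bounded coefficients. Therefore \eqref{bern}, \eqref{str}, interpolation with the conservation of the $L^2$ norm, and transference give
\begin{equation}\label{Vest}
\|v\|_{L^4(I;E_N)}\les\min(1,|I|^{1/4}N^{1/2}),\qquad
\big\|\jb{x/L}^{-1}v\big\|_{L^4(I;L^2)}\les\min(1,L/N)^{1/4},
\end{equation}
whenever $v$ is an $N$-atom, or $v=\Pi_Nv$ and $\|v\|_{V(I)}\le1$.

\subsection{Variational formulation}
Let $Y=\P_nu$ under $\mu$, and let $f$ be a real polynomial on $\Ran\P_n$ which is bounded above. The Bou\'e--Dupuis formula \cite{BD,Ust}, after bounding the cost of a drift from below by the Cameron--Martin norm of its integral, gives
\begin{equation}\label{BDf}
\log\E e^{f(Y)}\le\E\sup_{h\in\Ran\P_n}\big(f(Y+h)-\|h\|_{\H^1}^2\big).
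\end{equation}

\subsection{Stochastic tools}
We use the Gaussian Poincar\'e and concentration inequalities \cite{Bog}, and two facts on Wiener chaos. First, if $X$ is a Gaussian polynomial of degree at most $k$ with values in a Banach space, then
\begin{equation}\label{hyper}
\|X\|_{L^r(\mu)}\les_kr^{k/2}\|X\|_{L^1(\mu)},\qquad r\ge1;
\end{equation}
see \cite[\S3.2]{PG}. Second, a Hilbert-valued multiple Wiener integral with kernel $f$, symmetric or not, has mean square at most $k!\|f\|^2$. Hence, in bounding the mean square of a linear image of a Wick product, we may replace the factors by independent copies, at the cost of a constant. We call this \emph{decoupling}.

\begin{lemma}\label{Lsup}
Let $\Omega$ be a product of at most three intervals of length at least $1$, possibly unbounded. Let $f(\omega)$, $\omega\in\Omega$, be a $C^1$ family of Banach-valued Gaussian polynomials of degree at most $k$, with $\|f(\omega)\|_{L^2(\mu)}\le\kappa$. Assume that the functions $\|f(\omega)\|_{L^2(\mu)}$ and $\|\nabla f(\omega)\|_{L^2(\mu)}$ have norms $O(\kappa\Ld^C)$ in $L^2(\Omega)\cap L^\infty(\Omega)$. Then
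\[
\Big\|\sup_\omega\|f(\omega)\|\Big\|_{L^r(\mu)}\les r^{k/2}\kappa\qquad\text{for all }r\ge4\ell_\Ld .
\]
\end{lemma}

\begin{proof}
The embedding $W^{1,4}\subset L^\infty$ on cubes of side $\delta=\Ld^{-C}$ gives
\[
\sup_\omega\|f\|\les\delta^{-3/r}\big(\|f\|_{L^r(\Omega)}+\delta\|\nabla f\|_{L^r(\Omega)}\big),
\]
uniformly in $r\ge4$. Take $L^r(\mu)$ norms, and use Fubini's theorem, \eqref{hyper} and $\Ld^{1/r}\le2$.
\end{proof}

In all applications, the second hypothesis is immediate from \eqref{bern}.

\section{Gibbs measure: construction and singularity}

Throughout this section $\ld>0$. The covariance of $\P_nu$ under $\mu$ is $G_n=\sum_{L\le n}C_L(0)$. By \eqref{HS}, $\|C_L(0)\|_{L^4(\R^4)}\les1$, so Wick's theorem gives
\begin{equation}\label{var}
\E R_n=0,\qquad \E R_n^2=\tfrac12\,\E\|\P_nF_n\|_{\H^{-1}}^2=\iint G_n^4\les\ell_n^4 .
\end{equation}
Put $\mathsf a_n^2=1+\|\P_nu\|_{L^\infty}^2+\|\sigma_n\|_{L^\infty}$. Applying Lemma \ref{Lsup} to each $\Pi_Lu$, we get $\|\mathsf a_n\|_{L^r(\mu)}\les_r\ell_n^{3/2}$.

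\begin{lemma}\label{Lexp}
For all $\ld>0$ and $K\ge0$, we have $\log\E\exp\big(K|\jb{u,h_0}|^2-\ld R_n\big)\les_{K}\ell_n^9$.
\end{lemma}

\begin{proof}
Expanding the quartic polynomial, and applying Young's inequality to the term cubic in $h$, we find
\[
R_n(Y+h)\ge R_n(Y)-2\|\P_nF_n(Y)\|_{\H^{-1}}\|h\|_{\H^1}-C\mathsf a_n^2\|h\|_{L^2}^2+\tfrac14\|h\|_{L^4}^4 .
\]
Since $\|h\|_{\H^1}^2\ge\|xh\|_{L^2}^2$, the quantity maximized in \eqref{BDf} is at most
\[
2K|\jb{Y,h_0}|^2-\ld R_n(Y)+C\|\P_nF_n(Y)\|_{\H^{-1}}^2+\int\Big(\big(C\mathsf a_n^2-\tfrac12|x|^2\big)|h|^2-\tfrac\ld4|h|^4\Big)dx .
\]
The integrand is at most $C\mathsf a_n^4\ind_{\{|x|\le C\mathsf a_n\}}$, so the integral is at most $C\mathsf a_n^6$. Take expectations and use \eqref{var}.
\end{proof}

Let $\beta_n=\frac{\ld^2}2\E R_n^2$ and $f_n=\exp(-\ld R_n-\beta_n)$.

\begin{proposition}\label{Pstep}
For $M\le n$ and $E\in\F_M$,
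\begin{equation}\label{step}
\big|\E[f_n\ind_E]-\E[f_M\ind_E]\big|\les M^{-1/2}\,\E[f_M\ind_E]+\exp(-M^{1/20}).
\end{equation}
\end{proposition}

\begin{proof}
Both error terms are summable over dyadic $M$, so by iteration it suffices to take $n=2M$. Let $B$ be a complex cylindrical Brownian motion independent of $\P_Mu$. For $0\le t\le1$, put
\[
Y(t)=\P_Mu+\Pi_{2M}\L^{-1/2}B(t),\qquad \sigma(t)=\E|Y(t)|^2 .
\]
Define $R(t)$ and $F(t)$ as $R_n$ and $F_n$, with $(Y(t),\sigma(t))$ in place of $(\P_nu,\sigma_n)$. By It\^o's formula, $R(t)$ is a martingale going from $R_M$ to $R_{2M}$, with quadratic variation
\[
[R]_1=2\int_0^1\Psi(t)\,dt,\qquad \Psi(t)=\|\Pi_{2M}F(t)\|_{\H^{-1}}^2 .
\]
As in \eqref{var}, $\E\Psi(t)\les\ell_M^3$. The derivative of $\Psi(t)$ with respect to $Y(t)$ in a direction $h$ is bounded by
\[
C\|\L^{-1}\Pi_{2M}F(t)\|_{L^2}\big(\|Y(t)\|_{L^\infty}^2+\|\sigma(t)\|_{L^\infty}\big)\|h\|_{L^2},
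\]
and the first norm is at most $M^{-1}\Psi(t)^{1/2}$. The covariance of $Y(t)$ is at most the identity on $L^2$. Thus Poincar\'e's inequality and \eqref{hyper} give $\operatorname{Var}\Psi(t)\les M^{-2}\ell_M^C$.

It follows that $\Xi=\frac{\ld^2}2([R]_1-\E[R]_1)$, a chaos of degree at most six, has $L^2$ norm $O(M^{-2/3})$. By \eqref{hyper}, the event $\mathcal O=\{|\Xi|>M^{-1/2}\}$ has probability $O(\exp(-cM^{1/18}))$. Now
\[
f_{2M}=f_M\,\mathcal E\,e^{\Xi},\qquad \mathcal E=\exp\Big(-\ld\big(R(1)-R(0)\big)-\frac{\ld^2}2[R]_1\Big).
\]
Since $R(t)\ge-\int\sigma(t)^2$, the exponential local martingale is bounded given $\F_M$, and so $\E[\mathcal E\,|\,\F_M]=1$. Both $f_{2M}$ and $f_M\mathcal E$ are at most $e^{-\ld R_{2M}}$. Hence the left side of \eqref{step} is bounded by
\[
\E\big[|f_{2M}-f_M\mathcal E|\ind_E\big]\le2M^{-1/2}\E[f_M\ind_E]+\E\big[e^{-\ld R_{2M}}\ind_{\mathcal O}\big].
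\]
Cauchy--Schwarz and Lemma \ref{Lexp}, with $2\ld$ in place of $\ld$, finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Taking for $E$ the whole space in \eqref{step}, we see that $\E f_n$ is bounded and Cauchy. By Jensen's inequality and \eqref{var}, $\E f_M\ge\exp(-C\ell_M^4)$. So \eqref{step} with one large $M$ shows that the limit is positive. Consequently
\[
\sup_{E\in\F_M}|\rho_n(E)-\rho_M(E)|\les M^{-1/2},\qquad n\ge M .
\]
All finite-dimensional marginals of $\rho_n$ thus converge in total variation. By Kolmogorov's theorem they define a measure $\rho=\rho_\infty$ on formal Hermite series, and \eqref{TV} holds. From \eqref{step}, Cauchy--Schwarz and Lemma \ref{Lexp} we also obtain, for $E\in\F_M$,
\begin{align}
\rho(E)&\les\rho_M(E)+\exp(-M^{1/20}),\label{tr1}\\
\rho_n(E)&\les\exp(C\ell_M^9)\,\mu(E)^{1/2}+\exp(-M^{1/20})\qquad\text{for all }n\le\infty.\label{tr2}
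\end{align}

By Lemma \ref{Lsup}, the event $\|\jb{x/L}^2\Pi_Lu\|_{L^\infty}>C\ell_L^6$ has $\mu$-probability at most $\exp(-\ell_L^{12})$. Outside it, $\|\Pi_Lu\|_{L^2}\les L\ell_L^6$. By \eqref{tr2}, the $\rho_n$-probabilities of these events are summable in $L$, uniformly in $n\le\infty$. Hence $\rho$ is carried by $\H^{-1-\eps}$, the family $\{\rho_n\}$ is tight there, and $\rho_n\to\rho$ weakly.

Lemma \ref{Lexp} and \eqref{tr1} with $M\sim r^{60}$ give $\rho(|\jb{u,h_0}|>r)\les_Ke^{-Kr^2}$ for every $K$. The law of $\jb{u,h_0}$ is absolutely continuous, being a total variation limit of such laws. So it is not Gaussian.

Finally, let $G$ be the kernel of $\L^{-1}$. Integrating \eqref{mehler} over $\tau\sim|x|^{-2}$ shows that $G(x,y)\gtrsim1$ for $|x|\ge1$ and $|x-y|\le|x|^{-1}$. Hence $\iint G^4=\infty$. Since $G_n\to G$ in $L^2_{\rm loc}$ by \eqref{row}, Fatou's lemma gives $\beta_n\to\infty$. The events $\mathcal O_n=\{\ld R_n\le-\beta_n/2\}\in\F_n$ satisfy $\mu(\mathcal O_n)\le8/\beta_n$ and $\rho_n(\mathcal O_n^c)\les e^{-\beta_n/2}$. By \eqref{TV}, $\rho(\mathcal O_n)\to1$. Therefore $\rho\perp\mu$.
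\end{proof}

\section{Random data: the free wave and two iterates}

Given $u_0$, let $z=S(t)u_0$ and $z_L=\Pi_Lz$. Under $\mu$ the $z_L$ are independent, and
\[
\E\big[z_L(t,x)\overline{z_L(t',y)}\big]=C_L(t-t';x,y).
\]
For $L_1\ge L_2$, the symbol $W=W_{L_1,L_2}$ stands for either of the functions
\[
z_{L_1}z_{L_2},\qquad \re(z_{L_1}\overline{z_{L_2}})-\ind_{\{L_1=L_2\}}C_{L_1}(0;x,x).
\]
We write $W\odot v$ for $W\bar v$ in the first case and for $Wv$ in the second. With $F_1=0$, set
\[
G_{M,J}=\Pi_M\big(F_J(z)-F_{J/2}(z)\big),\qquad \zeta_{M,J}=\I G_{M,J}.
\]
Put $\eta=\frac1{100}$, $\tau_L=L^{-2}\ell_L^{12}$ and $r_L=L^{-1}\exp(\ell_L^\eta)$. Tile $\R\times\R^2$ by boxes of size $\tau_L\times r_L\times r_L$, and let $\mathcal Q_L$ be the set of those that meet $I_0\times\{|x|\le L^2\}$.

\begin{definition}\label{Ddata}
For $n\le\infty$, let $\fA_n(u_0)$ be the least $A\in[1,\infty]$ such that the following bounds hold whenever all frequencies involved are at most $n$:
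\begin{align}
&\|\jb{x/L}^2z_L\|_{L^\infty_{t,x}}\le A\ell_L^6,\qquad \|(1-\Delta)^{-1}z_L\|_{L^\infty_{t,x}}\le AL^{-1/2},\tag{A1}\\
&\|(1-N^{-2}\Delta)^{-1}W_{L_1,L_2}\|_{L^\infty_{t,x}}\le A\ell_{L_1}^{12}N(L_1L_2)^{-1/2}\qquad(N\le L_1),\tag{A2}\\
&\max_{Q\in\mathcal Q_L}\big\|(|z_L|-\ell_L^\eta)_+\big\|_{L^4(Q)}\le A\tau_L^{1/2},\tag{A3}\\
&\sup_{t\in\R,\ t'\in I_0}\|S(t)\zeta_{M,J}(t')\|_{E_M}\le A\Ld^{-1/20},\tag{A4}\\
&\big\|\Pi_N\I(W_{L_1,L_2}\odot\zeta_{M,J})\big\|_{V(I_0)}\le A\Ld^{-1/500}.\tag{A5}
\end{align}
\end{definition}

Note that $\fA_n$ depends only on $\P_nu_0$ and is non-decreasing in $n$. This section proves the following tail bound.

\begin{proposition}\label{Pdata}
The event $\{\fA_\infty>A\}$ has probability at most $C\exp(-cA^{1/20})$ under $\mu$. If $\ld>0$, the same holds under $\rho_n$, uniformly in $n\le\infty$.
\end{proposition}

It is enough to show that, for $A$ larger than a fixed constant, each single bound in Definition \ref{Ddata} satisfies
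\begin{equation}\label{tail}
\mu(\text{the bound fails})\les\exp\big(-cA^{2/5}\ell_\Ld^{12}\big).
\end{equation}
Indeed, there are $O(\ell_\Ld^4)$ bounds with largest frequency $\Ld$, and they define events in $\F_\Ld$. Apply \eqref{tr2} with $M\sim A\Ld$, note that $\ell_M^9\ll A^{2/5}\ell_\Ld^{12}$ for large $A$, and sum over $\Ld$.

\subsection{The free wave}
\begin{proof}[Proof of \eqref{tail} for \textup{(A1)--(A3)}]
The operator $(1-N^{-2}\Delta)^{-1}$ is convolution with a kernel of $L^2$ norm $O(N)$. By \eqref{HS}, $\jb{x/L}^2z_L$ has pointwise variance $O(1)$. The covariance operator of $z_L(t)$ has norm $O(L^{-2})$, so $(1-\Delta)^{-1}z_L$ has variance $O(L^{-2})$. By Wick's theorem and \eqref{schur}, the function in (A2) has variance $O(N^2/(L_1L_2))$. Lemma \ref{Lsup} and Chebyshev's inequality with $r=cA\ell_\Ld^{12}$ prove \eqref{tail} for (A1) and (A2).

For a fixed box $Q$, the norm in (A3) is a Lipschitz function of $u_0$ in the $\H^1$ norm, with constant $O(L^{-1})$ by \eqref{str}. Its fourth moment is at most
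\[
C\tau_Lr_L^2\exp(-c\ell_L^{2\eta})\les L^{-4}.
\]
By Gaussian concentration, it exceeds $A\tau_L^{1/2}=AL^{-1}\ell_L^6$ with probability at most $\exp(-cA^2\ell_L^{12})$. Since $\#\mathcal Q_L\les L^C$, a union bound gives the claim.
\end{proof}

The next lemma is deterministic. For $f=\Pi_Mf$, let
\[
\|f\|_{\mathsf S_M}=\|f\|_{L^2_{t,x}}+\max_{L\le M}\,(M/L)^{1/4}\big\|\jb{x/L}^{-1}f\big\|_{L^2_{t,x}} .
\]
By \eqref{Vest}, this is $O(1)$ for $M$-atoms and $O(\|f\|_V)$ in general. Given $L_1\ge L_2$, $M$ and $N$, we denote by $D$ the ratio of the largest of these four frequencies to the smallest.

\begin{lemma}\label{Loff}
Assume \textup{(A1)} and \textup{(A2)}. If $f=\Pi_Mf$ and $g=\Pi_Ng$, then
\[
\Big|\iint W_{L_1,L_2}\,f\,g\,dx\,dt\Big|\les A^2\ell_\Ld^{12}D^{-1/12}\|f\|_{\mathsf S_M}\|g\|_{\mathsf S_N}.
\]
\end{lemma}

\begin{proof}
Let $N_0=\min(M,N,L_2)$ and $N_1=\max(M,N)$. By (A1) and \eqref{HS}, $|W|\les A^2\ell_\Ld^{12}\jb{x/L_2}^{-2}$. This settles the case $D=1$, so let $D>1$.

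Suppose that $N_1/N_0\ge D^{1/3}$. The factor among $W,f,g$ that carries the frequency $N_0$ absorbs a weight $\jb{x/N_0}$, by the last bound or by \eqref{bern}. Put the inverse weight on the one of $f,g$ with frequency $N_1$. This gains $(N_0/N_1)^{1/4}\le D^{-1/12}$.

Otherwise $L_1=\Ld>N_1$ and $L_1L_2\ge DN_0^2\ge D^{1/3}N_1^2$. By \eqref{bern},
\[
\|(1-N_1^{-2}\Delta)(fg)\|_{L^1_{t,x}}\les\|f\|_{L^2_{t,x}}\|g\|_{L^2_{t,x}},
\]
so (A2) gains $D^{-1/6}$.
\end{proof}

\subsection{The first iterate}
Write $\J_IG=\int_IS(-t)G(t)\,dt$. The letter $\xi_L$ denotes $z_L$ or $\overline{z_L}$, or an independent copy of one of them.

\begin{lemma}\label{Ldec}
If $\xi_{L_1}$, $\xi_{L_2}$ and the random field $\Theta$ are independent, then
\[
\E\big\|\J_I\Pi_N(\xi_{L_1}\xi_{L_2}\Theta)\big\|_{L^2}^2\les|I|\,\frac N{L_1}\,\frac{\ell_{L_2}^2}{L_2^2}\,\sup_t\E\|\Theta(t)\|_{L^2}^2 .
\]
\end{lemma}

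\begin{proof}
Expanding the square bounds the left side by
\[
\int_I\!\int_I\|C_{L_2}(t-t')\|_{L^\infty}\,\E\iint|K_NC_{L_1}|(t-t';x,y)\,|\Theta(t,x)|\,|\Theta(t',y)|\,dx\,dy\,dt\,dt' .
\]
Now use \eqref{schur} and \eqref{decor}.
\end{proof}

\begin{lemma}\label{Lfirst}
For every interval $I$ and every unit vector $\phi\in\Ran\Pi_M$,
\begin{gather}
\E\|\J_IG_{M,J}\|_{L^2}^2\lea|I|\min(1,M/J),\label{f1}\\
\E|\jb{\J_IG_{M,J},\phi}|^2\lea M^{-2}\Ld^{-2/5},\label{f2}\\
\E\|\zeta_{M,J}\|_{\mathsf S_M}^2\lea\min(1,M/J).\label{f3}
\end{gather}
\end{lemma}

\begin{proof}
The function $F_J(z)-F_{J/2}(z)$ is a sum of $O(\ell_J^2)$ Wick products of three factors. By decoupling, it suffices to prove \eqref{f1} and \eqref{f2} for $\Pi_M(\xi_J\xi_{J_2}\xi_{J_3})$, with independent factors and $J\ge J_2\ge J_3$. Recall that $\E\|\xi_L(t)\|_{L^2}^2\les L^2$. If $M\ge J^{1+\eps}$, then \eqref{prod} bounds both quantities by $C_\eps|I|^2M^{-10}$. So assume $M\le J^{1+\eps}$. Then \eqref{f1} is Lemma \ref{Ldec} with $\Theta=\xi_{J_3}$.

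For \eqref{f2}, let $w=S(t)\phi$. The variance is at most
\[
\int_I\!\int_I\|C_J(t-t')\|_{L^\infty}\iint|C_{J_2}C_{J_3}|(t-t';x,y)\,|w(t,x)|\,|w(t',y)|\,dx\,dy\,dt\,dt' .
\]
By \eqref{schur}, the inner integral is $O(J_3^{-2})$. By \eqref{HS}, it is also $O(J_3^2m(t)m(t'))$, where $m(t)=\|\jb{x/J_3}^{-1}w(t)\|_{L^2}$. By \eqref{str}, $\|m\|_{L^2_t}^2\les J_3/M$. So \eqref{decor} and Young's inequality show that the variance is
\[
\lea J^{-2}\min(J_3^{-2},J_3^3/M)\le J^{-2}M^{-2/5}.
\]
This gives \eqref{f2}.

For \eqref{f3}, fix $L\le M$ and cut $I_0$ into intervals $[t_j,t_{j+1}]$ of length comparable to $\tau=(L/M)^{1/2}$. On each of them,
\[
\zeta_{M,J}(t)=-iS(t)\big(\J_{[0,t_j]}G_{M,J}+\J_{[t_j,t]}G_{M,J}\big).
\]
Apply \eqref{str} to the first term and \eqref{f1} to both. This yields
\[
\E\big\|\jb{x/L}^{-1}\zeta_{M,J}\big\|_{L^2_{t,x}}^2\lea\Big(\frac L{\tau M}+\tau\Big)\min(1,M/J),
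\]
and \eqref{f3} follows by summing over $L$.
\end{proof}

\begin{proof}[Proof of \eqref{tail} for \textup{(A4)}]
Let $f=M^{-|a|-|b|}x^a\partial^bS(t)\zeta_{M,J}(t')$ with $|a|+|b|\le2$. By \eqref{bern}, $f(x)$ is the pairing of $\J_{[0,t']}G_{M,J}$ with a deterministic vector of norm $O(M)$. Hence \eqref{hyper}, \eqref{f2} and \eqref{f1} give
\[
\E\|f\|_{L^4}^4\les\sup_x\E|f(x)|^2\cdot\E\|f\|_{L^2}^2\lea\Ld^{-2/5}.
\]
Apply Lemma \ref{Lsup} in $(t,t')\in[0,\pi]\times I_0$ with $\kappa\sim\Ld^{-1/11}$, and then Chebyshev's inequality.
\end{proof}

\subsection{The second iterate}
\begin{proof}[Proof of \eqref{tail} for \textup{(A5)}]
Let $U=\Pi_N(W_{L_1,L_2}\odot\zeta_{M,J})$, and recall that now $\Ld=\max(L_1,M,N,J)$. As $U$ has degree five, by \eqref{hyper} it suffices to prove
\begin{equation}\label{second}
\E\|\I U\|_{V(I_0)}\lea\Ld^{-1/240}.
\end{equation}

\noindent$\bullet$ \textbf{Case 1:} $\min(L_2,M,N)\le\Ld^{9/10}$.

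We already know that the best constant in (A1)--(A2) has moments of all orders under $\mu$. So \eqref{dual}, Lemma \ref{Loff} and \eqref{f3} give
\[
\E\|\I U\|_{V(I_0)}\lea D^{-1/12}\min(1,M/J)^{1/2}.
\]
If $D\ge\Ld^{1/20}$, this proves \eqref{second}. Otherwise $L_1,M,N<\Ld^{19/20}$, so $J=\Ld$ and $M/J\le\Ld^{-1/20}$, which again suffices.

\smallskip
\noindent$\bullet$ \textbf{Case 2:} $L_1,L_2,M,N\in[\Ld^{9/10},\Ld]$.

We claim that, for every interval $I$,
\begin{equation}\label{claim}
\E\|\J_IU\|_{L^2}^2\les\Ld^{-1}.
\end{equation}
The function $W$ is a linear combination of Wick products of $\xi_{L_1}$ and $\xi_{L_2}$, and $\zeta_{M,J}$ lies in the third chaos. By the product formula, $W\odot\zeta_{M,J}$ is a sum of Wick ordered terms in which zero, one or two factors of $W$ are contracted with factors of $\zeta_{M,J}$. There are $O(\ell_\Ld^2)$ terms, and we estimate each by decoupling.

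\emph{No contraction.} Apply Lemma \ref{Ldec} with $\Theta$ an independent copy of $\zeta_{M,J}$ or of its conjugate. By \eqref{f1}, the contribution to \eqref{claim} is $\lea NL_1^{-1}L_2^{-2}\le\Ld^{-17/10}$.

\emph{One contraction.} The decoupled term is $\xi_{L'}\Gamma$, where $\{L,L'\}=\{L_1,L_2\}$ and
\[
\Gamma(t,x)=\int_0^t\!\int k(t';x,y)\,(\xi_{J_1}\xi_{J_2})(t-t',y)\,dy\,dt',\qquad |k|=|K_MC_L| .
\]
Since $\xi_{L'}$ has bounded variance, it suffices to bound $\E\|\Gamma(t)\|_{L^2}^2$. By \eqref{HS}, $\|C_{J_1}C_{J_2}\|_{L^1(\R^4)}\les1$ at all times. Hence
\[
\E\|\Gamma(t)\|_{L^2}^2\les\int_{I_0}\!\int_{I_0}\sup_{y,y'}\int|k(t';x,y)|\,|k(t'';x,y')|\,dx\,dt'dt'' .
\]
By symmetry we may restrict to $|\sin2t'|\le|\sin2t''|$. For fixed $t''$, such $t'$ form a set of measure $O(|\sin2t''|)$. By \eqref{row} and \eqref{disp},
\[
\int|k(t';x,y)|\,dx\les M/L,\qquad |k(t'';x,y')|\lea L^{-2}\big(\Ld^{-2}+|\sin2t''|\big)^{-2}.
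\]
Therefore $\E\|\Gamma(t)\|_{L^2}^2\lea ML^{-3}\le\Ld^{-17/10}$.

\emph{Two contractions.} The term is $\int_0^t\!\int k(t';x,y)\xi_{J_1}(t-t',y)\,dy\,dt'$, with $|k|=|K_MC_{L_1}C_{L_2}|$ and $J_1\le J$. By \eqref{schur} and \eqref{decor}, its norm in $L^2(\mu;L^2_x)$ is
\[
\lea ML_1^{-1}L_2^{-2}J_1\le\Ld^{-7/10}.
\]
This completes the proof of \eqref{claim}.

Lemma \ref{Lsup}, applied in the endpoints of $I$, now gives $\E\sup_I\|\J_IU\|_{L^2}\lea\Ld^{-1/2}$. On the other hand, $\E\|U\|_{L^1_tL^2_x}\lea1$ by (A1) and \eqref{f1}. From the definition of the $V$ norm,
\[
\|\I U\|_{V(I_0)}\le2\,\|U\|_{L^1_tL^2_x}^{1/p}\,\sup_I\|\J_IU\|_{L^2}^{1/q},
\]
so \eqref{second} follows from H\"older's inequality.
\end{proof}

Proposition \ref{Pdata} is proved.

\section{Remainder: local bounds and stability}

This section is deterministic, and $\ld\in\R$ is arbitrary. We fix $u_0$ and $n\le\infty$ with $\fA_n(u_0)\le A<\infty$. All frequencies are at most $n$.

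\subsection{The linearized term}
By (A1), multiplication by $z_L$ costs a factor $\ell_L^6$. On solutions of the linear equation it costs much less.

\begin{lemma}\label{Lpeak}
If $N\le L\exp(\ell_L^\eta/2)$, then
\[
\|z_L\,S(t)\Pi_N\phi\|_{L^2(I\times\R^2)}\les A\ell_L^\eta\,(|I|+\tau_L)^{1/2}\|\phi\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Let $v=S(t)\Pi_N\phi$. By (A1), $|z_L|\les A$ for $|x|\ge L^2$. So it suffices to estimate $(|z_L|-\ell_L^\eta)_+v$ on the boxes $Q\in\mathcal Q_L$ which meet $I\times\R^2$.

Let $\chi$ be a smooth cut-off adapted to $Q$, equal to $1$ on $Q$ and supported in the tripled box $Q^*$. Then
\[
(i\partial_t-\L)(\chi v)=(i\partial_t\chi+\Delta\chi)v+2\nabla\chi\cdot\nabla v .
\]
By Duhamel's formula and \eqref{str}, $\|v\|_{L^4(Q)}$ is controlled by the $L^1_tL^2_x$ norm of the right side. Together with (A3) and H\"older's inequality, this gives
\[
\big\|(|z_L|-\ell_L^\eta)_+v\big\|_{L^2(Q)}\les A\Big(1+\frac{\tau_L}{r_L^2}\Big)\|v\|_{L^2(Q^*)}+A\frac{\tau_L}{r_L}\|\nabla v\|_{L^2(Q^*)} .
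\]
Here $\tau_L/r_L^2\les1$, and $\tau_L/r_L\les N^{-1}$ by the assumption on $N$. Square, sum over $Q$ using the bounded overlap of the $Q^*$, and apply \eqref{bern}.
\end{proof}

Let $\gamma_N=\ell_N^{9/10}$ and $c_1=\frac1{2400}$.

\begin{lemma}\label{Llin}
If $I=[a,b]$ has length at most $1/\gamma_N$, then
\[
\big\|\Pi_N\I_a(W_{L_1,L_2}\odot\Pi_My)\big\|_{V(I)}\les A^2(|I|/D)^{c_1}\|\Pi_My\|_{V(I)} .
\]
\end{lemma}

\begin{proof}
Let $f=\Pi_My$ with $\|f\|_{V(I)}=1$, and let $w$ be an $N$-atom on $I$. By \eqref{dual} we have to bound $\mathsf b=|\int_I\int(W\odot f)\overline w|$. By (A1), $\mathsf b\les A^2\ell_\Ld^{12}|I|$. The geometric mean of this with Lemma \ref{Loff} gives
\begin{equation}\label{b1}
\mathsf b\les A^2\ell_\Ld^{12}(|I|/D)^{1/24}.
\end{equation}
If $D>\exp(\ell_\Ld^\eta/4)$, then $\ell_\Ld^{12}\les D^{1/48}$ and we are done.

Otherwise each of the four frequencies $L$ has $\ell_L\ge\ell_\Ld/2$, and Lemma \ref{Lpeak} applies to the pairs $(L_1,M)$ and $(L_2,N)$. Transference with $r=2$ gives
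\[
\|z_{L_1}f\|_{L^2(I\times\R^2)}\les A\ell_\Ld^{\eta-9/20}.
\]
Next, interpolate Lemma \ref{Lpeak} with the $L^\infty_tL^2_x$ bound given by (A1), and use transference with $r=q$. Since $6(1-\frac2q)=\frac27$, we get
\[
\|z_{L_2}w\|_{L^2(I\times\R^2)}\les\|z_{L_2}w\|_{L^q(I;L^2)}\les A\ell_\Ld^{\eta+2/7}.
\]
The deterministic part of $W$ is bounded and contributes $O(|I|)=O(\ell_\Ld^{-9/10})$. As $2\eta+\frac27-\frac9{20}<-\frac18$, we conclude that $\mathsf b\les A^2\ell_\Ld^{-1/8}$. Take the geometric mean of this bound and \eqref{b1} with weights $\frac{99}{100}$ and $\frac1{100}$. The resulting power of $\ell_\Ld$ is negative.
\end{proof}

\subsection{The nonlinear terms}
Fix $0<\alpha\le10^{-4}$, and put $s_0=1.05\,\alpha$, $s_1=1.1\,\alpha$ and $\theta=\alpha/100$. Constants may now depend on $\alpha$. Define
\[
\|v\|_{Z(I)}=\sup_MM^\alpha\|\Pi_Mv\|_{L^4(I;E_M)} .
\]

\begin{lemma}\label{Lnl}
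Let $I=[a,b]$, $M_1\ge M_2\ge M_3$, and $\|f_i\|_{L^4(I;E_{M_i})}\le M_i^{-\alpha}$. Then, for $\xi_L\in\{z_L,\overline{z_L}\}$,
\[
\|\Pi_N\I_a(\xi_Lf_1f_2)\|_{V(I)}\les AN^{-s_1}\Ld^{-2\theta},\qquad
\|\Pi_N\I_a(f_1f_2f_3)\|_{V(I)}\les N^{-s_1}\Ld^{-2\theta}.
\]
\end{lemma}

\begin{proof}
We test against an $N$-atom $w$ and use \eqref{Vest}. Let $N_1=\max(N,M_1)$.

Consider the first product. If $L\le N_1^{10}$, place $\xi_L$ in $L^\infty_{t,x}$, place $f_1$ and $\jb{x/M_2}f_2$ in $L^4_{t,x}$, and place $\jb{x/M_2}^{-1}w$ in $L^2_{t,x}$. This gives
\[
A\ell_L^6\min(1,M_2/N)^{1/4}(M_1M_2)^{-\alpha}\le A\ell_L^6M_1^{-\alpha/4}N^{-7\alpha/4}\le A\ell_L^6N^{-s_1}N_1^{-\alpha/4},
\]
which suffices. If $L>N_1^{10}$, use the second bound in (A1) and $\|(1-\Delta)(f_1f_2\overline w)\|_{L^1_{t,x}}\les N_1^2$. This gives $AL^{-3/10}$, which also suffices.

For the second product, let $\mathsf m=(M_1M_2M_3)^{-\alpha}$. Placing all four functions in $L^4_{t,x}$ gives the bound $\mathsf m$. Since $\|\L(f_1f_2f_3)\|_{L^{4/3}_{t,x}}\les M_1^2\mathsf m$ and $\frac14N^2\L^{-1}w$ is an $N$-atom, we also have the bound $(M_1/N)^2\mathsf m$. A third bound is
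\[
\|f_1\|_{L^4_{t,x}}\|\jb{x/M_2}f_2\|_{L^4_{t,x}}\|f_3\|_{L^4_tL^\infty_x}\|\jb{x/M_2}^{-1}w\|_{L^4_tL^2_x}\les M_3(M_2/N)^{1/4}\mathsf m,
\]
where we used $W^{1,4}(\R^2)\subset L^\infty$. Taking a geometric mean, the pairing is at most a constant times
\[
\min(1,M_1/N)M_1^{-\alpha}\cdot\min(1,M_2^{5/8}N^{-1/8})M_2^{-\alpha}\le N_1^{-\alpha}N^{-\alpha/5}\le N^{-s_1}N_1^{-\alpha/10}.\qedhere
\]
\end{proof}

\subsection{The equation for the remainder}
For finite $n$ and $I=[a,b]$, write $\tilde z=\P_nz$ and $\tilde v=\P_nv$, and set
\begin{gather*}
\zeta^n=\I\,\P_nF_n(z)=\sum_{M,J\le n}\zeta_{M,J},\qquad
\cA_nv=\I_a\P_n\big(2(|\tilde z|^2-\sigma_n)\tilde v+\tilde z^2\overline{\tilde v}\big),\\
\cB_n(v)=\I_a\P_n\big(2\tilde z|\tilde v|^2+\overline{\tilde z}\,\tilde v^2+|\tilde v|^2\tilde v\big).
\end{gather*}
For $a=0$ we have the identity
\begin{equation}\label{expand}
\I\,\P_nF_n(z+v)=\zeta^n+\cA_nv+\cB_n(v).
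\end{equation}
Decompose the solution of \eqref{nlsn} as $u^n=\P_nz+v^n$, with $v^n=\ld\zeta^n+y^n$. Then, on $[a,b]$,
\begin{equation}\label{eqy}
y^n=S(t-a)y^n(a)+\ld\cA_ny^n+\ld^2\cA_n\zeta^n+\ld\cB_n(\ld\zeta^n+y^n).
\end{equation}
The expressions $\zeta^n$, $\cA_ny$, $\cA_n\zeta^n$ and $\cB_n(v)$ are sums of the dyadic pieces estimated above, over all frequencies at most $n$. For $n=\infty$ we define them by the full sums; the proof below shows that these converge absolutely in each dyadic block.

For $s\in\{s_0,s_1\}$, let
\[
\omega^s_N(t)=N^se^{-\gamma_Nt},\qquad \|y\|_{X^s([a,b])}=\sup_N\sup_{a\le t\le b}\omega^s_N(t)\|\Pi_Ny\|_{V([a,t])} .
\]
Since $|\gamma_N-\gamma_M|\le|\ell_N-\ell_M|^{9/10}$, we have, for $t\in I_0$,
\begin{equation}\label{weights}
N^{1.04\alpha}\les\omega_N^s(t)\le N^{s_1},\qquad \omega_N^s(t)/\omega_M^s(t)\les\max(N/M,M/N)^{2s}.
\end{equation}

\begin{proposition}\label{Pest}
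On any $I=[a,b]\subset I_0$, and for $s\in\{s_0,s_1\}$,
\begin{gather}
\|y\|_Z\les|I|^\theta\|y\|_{X^s},\qquad \|\cA_ny\|_{X^s}\les A^2|I|^\theta\|y\|_{X^s},\qquad \|\zeta^n\|_Z+\|\cA_n\zeta^n\|_{X^s}\les A,\label{e1}\\
\|\cB_n(v)-\cB_n(v')\|_{X^s}\les(A+\|v\|_Z+\|v'\|_Z)^2\|v-v'\|_Z .\label{e2}
\end{gather}
If $4\le n<\infty$, then also
\begin{equation}\label{e3}
\begin{gathered}
\|\zeta^n-\zeta^{n/2}\|_Z+\|\cA_n\zeta^n-\cA_{n/2}\zeta^{n/2}\|_{X^s}\les An^{-\theta},\\
\|(\cA_n-\cA_{n/2})y\|_{X^{s_0}}\les A^2n^{-\theta}\|y\|_{X^{s_1}},\qquad
\|\cB_n(v)-\cB_{n/2}(v)\|_{X^s}\les n^{-\theta}(A+\|v\|_Z)^3 .
\end{gathered}
\end{equation}
\end{proposition}

\begin{proof}
The first bound in \eqref{e1} follows from \eqref{Vest} and \eqref{weights}. The bounds on $\zeta^n$, $\cA_n\zeta^n$ and $\cB_n$ follow by summing (A4), (A5) and Lemma \ref{Lnl}. In the differences \eqref{e3}, only pieces with $\Ld=n$ occur.

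It remains to treat $\cA_ny$. Fix $N$ and $t\in I$. Let $t_j=t-j/\gamma_N$, and cut $[a,t]$ into the intervals $I_j=[t_{j+1},t_j]\cap[a,t]$, $j\ge0$. Then
\[
\|\Pi_My\|_{V(I_j)}\le\omega_M^s(t_j)^{-1}\|y\|_{X^s},\qquad \omega_N^s(t)=e^{-j}\omega_N^s(t_j).
\]
Split the forcing term according to the $I_j$ and apply Lemma \ref{Llin} to each part. With \eqref{weights}, this gives
\[
\omega_N^s(t)\|\Pi_N\cA_ny\|_{V([a,t])}\les A^2|I|^{c_1}\|y\|_{X^s}\sum_{j\ge0}e^{-j}\sum_{M,L_1,L_2}D^{2s-c_1}.
\]
For fixed $N$, there are $O((m+1)^3)$ triples with $D=2^m$, so the sum is bounded uniformly in $N$. For $\cA_n-\cA_{n/2}$ we have $D\ge n/N$, and therefore
\[
\omega_N^{s_0}/\omega_N^{s_1}\le(D/n)^{s_1-s_0}.
\]
Since $3s_1-s_0<c_1$, the same computation gives the remaining bound in \eqref{e3}.
\end{proof}

\begin{proposition}\label{Ploc}
\textup{(i)} Let $T=cA^{-2/\theta}$ with $c>0$ small. For finite $n$,
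\[
\|y^n\|_{X^{s_1}([0,T])}\les A^3,\qquad \|v^n\|_{Z([0,T])}\les A,\qquad \|S(t-t')v^n(T)\|_{Z(I_0)}\les A^3\quad\text{for all }t'\in\R .
\]

\noindent\textup{(ii)} Let $T\le T_0$ and $4\le n<\infty$. Suppose that $A$, $\|v^n\|_{Z([0,T])}$ and $\|v^{n/2}\|_{Z([0,T])}$ are at most $B$. Then
\[
\|y^n-y^{n/2}\|_{X^{s_0}([0,T])}\le\exp(CB^{2/\theta})\,n^{-\theta}.
\]

\noindent\textup{(iii)} If $n=\infty$ and $T\le T_0$, then \eqref{eqy} with $a=0$ and $y(0)=0$ has at most one solution in $X^{s_0}([0,T])$.
\end{proposition}

\begin{proof}
(i) By \eqref{e1} and \eqref{e2}, the right side of \eqref{eqy}, with $a=0$ and zero initial value, is a contraction on a ball of radius $CA^3$ in $X^{s_1}([0,T])$. On this ball $\|y\|_Z\le A$. By uniqueness for the ODE \eqref{nlsn}, the fixed point is $y^n$. The last bound follows from (A4) for $\zeta^n(T)$, and from \eqref{Vest} for $y^n(T)$.

(ii) Cut $[0,T]$ into $O(B^{2/\theta})$ consecutive intervals $I_1,I_2,\dots$ on which $B^2|I_j|^\theta$ is small. All norms below are finite, since $y^n$ is smooth and finite-dimensional. In the recursions, the first term on the right is absent for $j=1$. By \eqref{eqy}, \eqref{e1} and \eqref{e2},
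\[
\|y^n\|_{X^{s_1}(I_j)}\le2\|y^n\|_{X^{s_1}(I_{j-1})}+CB^3 .
\]
Hence these norms are at most $\exp(CB^{2/\theta})$. Now subtract the equations for $y^n$ and $y^{n/2}$ and use \eqref{e1}--\eqref{e3}. The terms containing $d=y^n-y^{n/2}$ carry a factor $B^2|I_j|^\theta$ and are absorbed. We obtain
\[
\|d\|_{X^{s_0}(I_j)}\le2\|d\|_{X^{s_0}(I_{j-1})}+Cn^{-\theta}\big(B^3+B^2\|y^n\|_{X^{s_1}(I_j)}\big).
\]
Iterate this bound. Since the weights decrease in time, the norm on $[0,T]$ is at most the sum of the norms on the $I_j$.

(iii) The same subtraction, with no truncation error, shows that the difference of two solutions vanishes on successive short intervals.
\end{proof}

\section{Global dynamics: convergence and invariance}

Complex conjugation preserves $\mu$, $\rho_n$ and $\rho$, and reverses time in the equations. So it suffices to work on $I_0=[0,T_0]$, and then to let $T_0$ run through $\pi\mathbb N$. We first reduce parts (i) and (ii) of Theorem \ref{T2} to a weak a priori bound.

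\begin{lemma}\label{Lcrit}
Let $\ld\in\R$, $\fA_\infty(u_0)<\infty$ and $T\le T_0$. Suppose that, for some constant $C$ and all large $n$,
\begin{equation}\label{apriori}
\|v^n\|_{Z([0,T])}\le(\log\ell_n)^C .
\end{equation}
Then \textup{(i)} and \textup{(ii)} of Theorem \ref{T2} hold on $I=[0,T]$.
\end{lemma}

\begin{proof}
By (A1), $u_0\in\H^{-1-\eps}$, so $\P_nz\to z$ in $C(I;\H^{-1-\eps})$. By (A4), $\zeta^n\to\zeta:=\zeta^\infty$ in $Z(I)$ and in $C(I;L^4)\subset C(I;\H^{-1})$. Since $\exp((\log\ell_n)^{C'})\le n^{\theta/2}$ for any $C'$ and all large $n$, Proposition \ref{Ploc}\,(ii) shows that $y^n$ converges to some $y$ in $X^{s_0}(I)\subset\mathcal Y(I)$. Hence
\[
u^n\to u=z+\ld\zeta+y\qquad\text{in }C(I;\H^{-1-\eps}).
\]
By Proposition \ref{Pest} and dominated convergence in the dyadic sums, $y$ solves \eqref{eqy} with $n=\infty$, $a=0$ and zero initial value.

Now let $y'\in\mathcal Y(I)$ be arbitrary. After decreasing $\alpha$, we have $y,y'\in X^{s_0}(I)$. Apply \eqref{expand} to $v'=\ld\zeta+y'$. The terms $\cA_nv'$ and $\cB_n(v')$ are partial sums of the series estimated in Proposition \ref{Pest}, and these series converge absolutely in $C(I;L^2)$ by \eqref{weights}. Hence, in $C(I;\H^{-1})$,
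\[
\lim_{n\to\infty}\I\,\P_nF_n(z+v')=\zeta+\cA_\infty y'+\ld\cA_\infty\zeta+\cB_\infty(v').
\]
Thus $z+v'$ solves \eqref{wnls} if and only if $y'$ solves \eqref{eqy} with $n=\infty$, $a=0$ and zero initial value. So $u$ is a solution, and it is unique in the stated class by Proposition \ref{Ploc}\,(iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
By Proposition \ref{Pdata}, $A=\fA_\infty(u_0)$ is finite $\mu$-almost surely. Proposition \ref{Ploc}\,(i) then gives \eqref{apriori} on an interval independent of $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
For large $n$, let $A_n=(\log\ell_n)^{40}$, $T_n=cA_n^{-2/\theta}$ and $t_j=jT_n$. Consider the event
\[
\mathcal O_n=\big\{u_0:\ \fA_n(\Phi_n(t_j)u_0)>A_n\text{ for some }0\le j\le T_0/T_n\big\}\in\F_n .
\]
The invariance of the truncated measure and Proposition \ref{Pdata} give
\[
\rho_n(\mathcal O_n)\les T_n^{-1}\exp\big(-c(\log\ell_n)^2\big)\les\ell_n^{-2}.
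\]
By \eqref{tr1}, the same bound holds for $\rho(\mathcal O_n)$, and it is summable over dyadic $n$. So $\rho$-almost every $u_0$ has $\fA_\infty(u_0)<\infty$ and lies in only finitely many $\mathcal O_n$.

Let $u_0\notin\mathcal O_n$, and put $v_j(t)=u^n(t)-S(t-t_j)u^n(t_j)$. For $t\in[t_j,t_{j+1}]$ we have the telescoping identity
\[
v^n(t)=v_j(t)+\sum_{i<j}S(t-t_{i+1})\,v_i(t_{i+1}).
\]
Proposition \ref{Ploc}\,(i), applied to each datum $u^n(t_i)$, bounds every term in $Z$ by $CA_n^3$. Thus
\[
\|v^n\|_{Z(I_0)}\les A_n^3/T_n .
\]
This is \eqref{apriori} with $T=T_0$, and Lemma \ref{Lcrit} proves (i) and (ii).

We turn to (iii). If $\psi$ is bounded and $\F_n$-measurable, then \eqref{TV} and the invariance of the truncated measure give
\begin{equation}\label{almost}
\int\psi(\Phi_n(t')u_0)\,d\rho=\int\psi(u_0)\,d\rho+O\big(n^{-1/2}\|\psi\|_{L^\infty}\big).
\end{equation}
Take $\psi=\varphi\circ\P_n$, with $\varphi$ bounded and continuous on $\H^{-2}$, and let $n\to\infty$. This shows that $\Phi(t')$ preserves $\rho$.

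For the group property, let $\mathsf d(f)=\min(1,\|f\|_{\H^{-2}})$ and $M\le n$. Apply \eqref{almost} to
\[
\psi(u_0)=\mathsf d\big(\Phi_n(t)u_0-\Phi_M(t)u_0\big).
\]
The map $\Phi_M(t)$ is continuous on $\H^{-2}$, so letting $n\to\infty$ gives
\[
\int\mathsf d\big(\Phi(t+t')u_0-\Phi_M(t)\Phi(t')u_0\big)\,d\rho=\int\mathsf d\big(\Phi(t)u_0-\Phi_M(t)u_0\big)\,d\rho .
\]
As $M\to\infty$, the right side tends to zero. By invariance, $\Phi_M(t)\Phi(t')u_0\to\Phi(t)\Phi(t')u_0$ almost surely. Hence $\Phi(t+t')=\Phi(t)\Phi(t')$ holds $\rho$-almost surely.
\end{proof}

\end{document}
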